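# Uniqueness of small $L^\infty$ entropy solutions to genuinely nonlinear $2\times2$ systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1970 Glimm and Lax constructed global solutions of genuinely nonlinear $2\times 2$ systems of conservation laws for all initial data that are small in $L^\infty$. We prove that these solutions are unique and depend Hölder continuously on the data, with no regularity assumption on the data. We also prove that every entropy solution of small amplitude has locally bounded variation at positive times and obeys the Glimm–Lax decay estimate. Uniqueness therefore holds among all small entropy solutions.

## 1. Introduction

Consider
$$u_t+f(u)_x=0,\qquad u\in\mathbb R^2. \tag{1}$$
Throughout, $f$ is smooth near $0$, $Df(0)$ has distinct real eigenvalues, and both fields are genuinely nonlinear. Fix a small convex neighbourhood $\Omega$ of $0$. It carries a uniformly convex entropy [18].

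An *entropy solution* is a weak solution $u:(0,T)\times\mathbb R\to\Omega$ with $\eta(u)_t+q(u)_x\le0$ for every $C^2$ entropy pair with $\eta$ convex. It has a Lipschitz *potential* $U$, unique up to a constant, with
$$U_x=u,\qquad U_t=-f(u).$$
We set $u(t)=U_x(t,\cdot)$ for every $t\ge0$, so initial data need only be attained weakly. For locally BV solutions of small amplitude, this admissibility condition is equivalent to the inequality for one uniformly convex entropy, and to Lax's condition, because weak Lax shocks have viscous profiles.

### Previous results

Glimm and Lax [14], and Bianchini, Colombo and Monti [4] in the present generality, proved the following (see also [10, §1]). If $\|\bar u\|_\infty$ is small, there is an entropy solution $u\in C([0,\infty);L^1_{loc})$ with $u(0)=\bar u$ and
$$|u|\le C\|\bar u\|_\infty^{1/2},\qquad TV(u(t);I)\le C\big(\|\bar u\|_\infty^{1/2}+|I|/t\big) \tag{2}$$
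for every interval $I$.

Uniqueness and stability are classical for data of small total variation [5, 6, 8, 9]. Chen, Krupa and Vasseur [11] extended uniqueness for such data, under structural assumptions, to bounded competitors with a strong trace property. Semigroups on $L^\infty$ were known only for special systems, notably Temple systems (Bressan and Goatin [7]) and systems with coinciding shock and rarefaction curves (Bianchini [3]).

For general systems (1), the best results on data of infinite variation were these.

- Bressan, Marconi and Vaidya [10] proved uniqueness among solutions with the faster decay $TV(u(t))\le Ct^{\alpha-1}$, $\alpha>0$.
- Cheng, Faile and Krupa [12] proved uniqueness in the class (2) for data in $W^{s,p}_{loc}$, $s>0$. The case of general small $L^\infty$ data is their Open Problem 1.

### New results

**Theorem A (stability).** Given $K\ge1$ and $0<\delta<1$, there are $\varepsilon_0,C,L>0$ with the following property. Let $u,v$ be entropy solutions that both satisfy, for some $\varepsilon\le\varepsilon_0$,
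$$|u|\le\varepsilon,\qquad TV(u(t);I)\le\varepsilon+K|I|/t\quad\text{for all }t>0\text{ and all intervals }I. \tag{3}$$
Let $Z=U-V$ be the difference of any potentials of $u$ and $v$. Then
$$|Z(t,x)|\le C\big(m+t^\delta m^{1-\delta}\big),\qquad m=\sup_{|y-x|\le Lt}|Z(0,y)|.$$
In particular, $u(0)=v(0)$ implies $u=v$.

**Theorem B (regularity).** There are $\varepsilon_0,C>0$ such that every entropy solution with $|u|\le\varepsilon\le\varepsilon_0$ satisfies
$$TV(u(t);I)\le C(\varepsilon+|I|/t)\quad\text{for all }t>0\text{ and all intervals }I.$$

**Corollary C (well-posedness).** Given $0<\delta<1$, there are $\varepsilon_0,\varepsilon_1>0$ such that each $\bar u$ with $\|\bar u\|_\infty\le\varepsilon_1$ is the initial value of exactly one global entropy solution with $|u|\le\varepsilon_0$. These solutions form a semigroup. For $0<t\le R$,
$$\int_{-R}^R|u(t)-v(t)|^2dx\le CR^\delta\Big(\int_{-CR}^{CR}|\bar u-\bar v|\,dx\Big)^{1-\delta}.$$
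Moreover, weak-$*$ convergence of the data implies $L^2_{loc}$ convergence of the solutions at every positive time.

Theorem A settles the Glimm–Lax uniqueness problem, and its proof uses only the classical BV theory. Theorem B also uses a trace theorem from Talamini's recent preprint [20], stated in Section 5. In all three statements the solutions themselves, and not only their data, are assumed small.

### Method

The function $Z$ is a nonlinear counterpart of the integral shift function of [3]. Two solutions with the same data always satisfy $Z(s)=O(s)$. It is therefore enough to show that $Z$ grows by at most $(t/s)^\delta$ between times $s$ and $t$. The sup norm by itself does not give a small exponent. We obtain one by also counting the oscillations of $Z$ at every amplitude.

For Theorem B we first prove some fractional regularity. We then show that the $L^2$ distance from $u(t)$ to functions with Glimm–Lax bounds grows by only a small power of the ratio of time scales. Together these facts force that distance to be zero.

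## 2. Preliminaries

We use the maximum norm on $\mathbb R^2$, and always $\{i,j\}=\{1,2\}$. The constants $C,c$ and those in $O(\cdot)$ depend only on $f$ unless indicated otherwise.

### 2.1 Normal form

By linear changes of $u$ and $(t,x)$, we may assume $f(0)=0$ and $Df(0)=\operatorname{diag}(\lambda_1^0,\lambda_2^0)=\operatorname{diag}(-1,1)$.

Next we make a change of Euler–Lagrange type, as in Wagner [22]. For $b\in\mathbb R^2$, put $y=x+b\cdot U(t,x)$ and $\tilde U(t,y)=U(t,x)$. If $|u|\le\varepsilon$, the map $(t,x)\mapsto(t,y)$ is bi-Lipschitz with differential $I+O(\varepsilon)$. The function $\tilde U$ is a potential for
$$\tilde u=\frac u{1+b\cdot u},\qquad \tilde f(\tilde u)=f(u)-\tilde u\,(b\cdot f(u)).$$
Entropy pairs correspond through $\tilde\eta=\eta/(1+b\cdot u)$ and $\tilde q=q-\tilde\eta\, b\cdot f(u)$. This is a perspective transformation, so it preserves convexity. It preserves the entropy inequalities because $\tilde\eta\,dy-\tilde q\,dt=\eta\,dx-q\,dt$.

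For two solutions we have $V(t,x)=\tilde V(t,y-b\cdot Z(t,x))$, and hence
$$|\tilde Z(t,y)-Z(t,x)|\le C\varepsilon|Z(t,x)|.$$
Thus Theorems A and B are invariant under this change, up to the values of the constants.

The change adds $b_j(\lambda_i^0-\lambda_j^0)u_iu_j$ to the quadratic part of $f_i$. Choosing $b$ suitably and rescaling the $u_i$, we may assume from now on that
$$f_i(u)=\lambda_i^0u_i+a_iu_i^2+c_iu_j^2+O(|u|^3),\qquad a_i>0, \tag{4}$$
and that $(\eta,q)$ is a smooth entropy pair with $\eta=\frac12(u_1^2+u_2^2)+O(|u|^3)$.

The averaged matrix $\int_0^1Df(su+(1-s)v)\,ds$ has eigenvalues
$$\lambda_i(u,v)=\lambda_i^0+a_i(u_i+v_i)+O(|u|^2+|v|^2). \tag{5}$$
We normalize its left eigenvectors $l_i(u,v)$ to have $i$-th component $1$, and write $\lambda_i(u)=\lambda_i(u,u)$. Let $w=u+O(|u|^2)$ be Riemann coordinates.

### 2.2 Front patterns

An *$i$-front* is a pair of states $\psi^\pm$ on the same $i$-Hugoniot curve. Its size is $\sigma=[w_i]$, and $[w_j]$ equals $\sigma^3$ times a smooth function. It is a *shock* if $\sigma<0$ and a *rarefaction front* if $\sigma>0$. Its Rankine–Hugoniot (RH) speed $\lambda_i(\psi^-,\psi^+)$ lies strictly between $\lambda_i(\psi^-)$ and $\lambda_i(\psi^+)$.

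A *front pattern* $\psi$ with parameter $\nu\le\varepsilon$ is built as follows.

- Start from a compactly supported step function bounded by $\varepsilon$. Resolve each jump into $1$-fronts followed by $2$-fronts, splitting rarefactions into fronts of size at most $\nu$.
- Move rarefaction fronts at their RH speeds. Move $i$-shocks along any Lipschitz curves of speed $\lambda_i^0+O(\varepsilon)$, such that all collisions are binary.
- Resolve each collision with at most one front of each family. The exception is a rarefaction of a family absent before the collision, which is split as above.

Adjacent rarefaction fronts of the same family never collide.

The total jump of $w$ is unchanged by a collision of fronts $\sigma',\sigma''$. This gives the classical interaction estimates: the sum of the sizes in each family changes by at most
$$\mathrm{err}=C|\sigma'\sigma''|(|\sigma'|+|\sigma''|)^n,$$
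where $n=1$ for equal families and $n=2$ for different families (cf. [10, Lemma 2.1]). Let $\mathcal E$ be the sum of all these errors.

**Lemma 1.** Suppose $TV\,\psi(0)\le\Theta$ and $\varepsilon(1+\Theta)^2$ is small. Then there are finitely many collisions in bounded time, rarefaction fronts have size at most $2\nu$, and
$$|\psi|\le C\varepsilon,\quad \sum_\alpha|\sigma_\alpha(t)|\le C\Theta,\quad \sum_{\rm collisions}|\sigma'\sigma''|\le C\Theta^2,\quad \mathcal E\le C\varepsilon^2(1+\Theta)^2.$$

*Proof.* Suppose $|\psi|\le b$ up to some time, with $b(1+\Theta)^2$ small. Glimm's interaction potential gives the second and third bounds.

A shock–rarefaction collision within one family lowers the total strength by $2\min(|\sigma'|,|\sigma''|)-O(\mathrm{err})$. So $\sum|\sigma'\sigma''|\le Cb\Theta$ over these collisions. The quantity $\sum\sigma_\alpha^2\le Cb\Theta$ changes by $2\sigma'\sigma''+O(b\,\mathrm{err})$ at collisions within one family, and by $O(b\,\mathrm{err})$ at the others. So $\sum|\sigma'\sigma''|\le Cb(\Theta+\mathcal E)$ over shock mergers. It follows that $\mathcal E\le Cb^2(1+\Theta)^2$.

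The sum of the sizes of the $i$-fronts to the left of $x$ equals $w_i(\psi(t,x))+O(b^2\Theta)$. The supremum over $x$ of its modulus grows by at most $\mathrm{err}$ at each collision. Hence $|\psi|\le C\varepsilon+Cb^2(1+\Theta)^2$, and induction over collisions closes with $b=C'\varepsilon$.

A rarefaction front shrinks when it meets a shock of its own family. Crossing a front $\sigma''$ of the other family multiplies its size by $1+O(\varepsilon^2|\sigma''|)$, and the total strength crossed is at most $C\Theta$. So the product of these factors is at most $2$.

The finiteness argument is as in [2]. Each splitting requires $\mathrm{err}\ge\nu$, so the number of fronts is eventually constant. From then on, each collision leaves a $1$-front on the left and a $2$-front on the right. Suppose collisions accumulate at a finite time. Take a maximal block of consecutive fronts in which each adjacent pair collides infinitely often. Its diameter tends to zero. But eventually its first member is always a $1$-front and its last is always a $2$-front, so its diameter increases. This is a contradiction. ∎

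*Front tracking approximations* are patterns in which shocks also move at their RH speeds, up to perturbations that prevent multiple collisions. We choose these perturbations to preserve the strict Lax inequalities, and so that their moduli, summed over all straight segments, total at most $\nu$.

For data of small total variation, sampled on finer and finer meshes, the limits as $\nu\to0$ are entropy solutions with small variation. By [8] they are the trajectories of the standard semigroup $S$. This semigroup is scale invariant, has propagation speed less than $2$, and evolves a Lax shock as a travelling wave [5].

## 3. Estimates for the BV semigroup

The *truncated variation* of a scalar function $g$ is
$$T_h(g;I)=\sup\sum_k\big(|g(y_k)-g(x_k)|-2h\big),$$
where the supremum is over finite, possibly empty, families $x_1<y_1\le x_2<y_2\le\cdots$ in $I$. Clearly
$$T_0=TV,\qquad T_h(g)=0\ \text{ if }|g|\le h,\qquad T_{h+h'}(g+\tilde g)\le T_h(g)+T_{h'}(\tilde g). \tag{6}$$
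For adjacent intervals, $T_h(g;I\cup I')\le T_h(g;I)+T_h(g;I')+2h$.

Fix a small $\delta_0$ depending only on $f$. For $\varepsilon\le\delta_0$, let $\mathcal D(\varepsilon)$ be the set of compactly supported $\bar u$ with
$$|\bar u|\le\varepsilon,\qquad TV\,\bar u\le\delta_0,\qquad TV(\bar u;I)\le\varepsilon+|I|\ \text{ for all intervals } I.$$

**Proposition 2.** Let $u,v$ be trajectories of $S$ with data in $\mathcal D(\varepsilon)$. Put $z=u-v$, $Z=U-V$, $M=\|Z(0)\|_\infty$ and $N=TV\,Z(0)$. Then:

(a) $\|Z(t)\|_\infty\le2M$ for $t\le 1$;

(b) $TV\,Z(1)\le CN$;

(c) $\|Z(1)\|_\infty\le(1+C\varepsilon)M+C\varepsilon N$;

(d) $T_{(1+C\varepsilon)M}(Z_i(1))\le C\varepsilon N$ for $i=1,2$.

The proof needs two lemmas. Variations of functions defined almost everywhere are essential variations.

**Lemma 3.** Let $u$ be as in Proposition 2.

(i) Along any Lipschitz curve $\gamma$, we have $\frac d{dt}U(t,\gamma(t))=\gamma'p-f(p)$ a.e., where $p(t)=u(t,\gamma(t)+)$.

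(ii) If $|\gamma'|\le2$ and $TV\gamma'\le1$, this derivative has variation at most $C\delta_0$.

(iii) From each point there is a backward curve reaching $t=0$ with $\gamma'=\lambda_i(p)$ a.e. and $TV\,p\le C\delta_0$.

We call the curves in (iii) *$i$-characteristics*. They are shock-free characteristics in the sense of Dafermos [13].

*Proof.* (i) The formula holds along almost every translate $\gamma+y$. Let $y\downarrow0$.

(ii) By lower semicontinuity we may take $\gamma$ polygonal and $u$ a front tracking approximation in general position with respect to $\gamma$. Consider
$$\Phi(t)=\sum_\alpha|\sigma_\alpha|\,\big((\dot x_\alpha-\gamma')\operatorname{sign}(\gamma-x_\alpha)\big)_+ .$$
When a front crosses $\gamma$, $\Phi$ drops by $|\sigma_\alpha||\dot x_\alpha-\gamma'|$. At a vertex of $\gamma$, it grows by at most $C\delta_0|\Delta\gamma'|$. At a collision it grows by at most $C|\sigma'\sigma''|$, up to speed perturbations, because the RH speed of each incoming front changes by at most a constant times the strength of the other. Hence
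$$\sum_{\rm crossings}|\sigma_\alpha||\dot x_\alpha-\gamma'|\le C\delta_0+C\nu.$$
The jump of $\gamma'u-f(u)$ at a crossing is $\pm(\gamma'-\dot x_\alpha)[u]$, up to errors of total size $O_\gamma(\nu)$. At a vertex it is $O(\varepsilon|\Delta\gamma'|)$. Let $\nu\to0$.

(iii) Take $i=1$; the other case is symmetric. In a front tracking approximation, go backward from a point by the following rule. If the rightmost front arriving at the point is a $1$-rarefaction front, follow it. Otherwise enter the region to the right of all arriving fronts, with the speed $\lambda_1$ of that region. The Lax inequalities make this possible and prevent the curve from reaching the interior of a $1$-shock segment. The result is a polygonal curve $\gamma^\nu$ whose right state $p^\nu$ satisfies $(\gamma^\nu)'=\lambda_1(p^\nu)+O(\nu)$.

No front ever arrives at $\gamma^\nu$ from the right. So each jump of $p^\nu$ is bounded by a constant times the strength of the fronts leaving to the right. That strength is lost from the total strength on or to the left of $\gamma^\nu$, which grows only by interaction errors. Hence $TV\,p^\nu\le C\delta_0$.

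A subsequence converges to $(\gamma,\hat p)$, with $\gamma'=\lambda_1(\hat p)$ and $\frac d{dt}U(t,\gamma)=\gamma'\hat p-f(\hat p)$. By (i), the states $\hat p$ and $p$ satisfy the RH condition with speed exactly $\lambda_1(\hat p)$. Therefore $\hat p=p$ a.e. ∎

**Lemma 4.** Estimate (b) holds. Moreover, for $k=1,2$,
$$\mu_k=\partial_t\big((u_k+v_k)z_k\big)+\partial_x\big((u_k+v_k)(f_k(u)-f_k(v))\big)$$
is a measure on $(0,1)\times\mathbb R$ of total variation at most $C\varepsilon N$.

*Proof.* We localize the weighted $L^1$ functional of Bressan, Liu and Yang [9], using the averaged matrix as in Hu and LeFloch [16]. Replace $u,v$ by front tracking approximations with no common front segment, and put $\zeta_k=l_k(u,v)\cdot z$.

At a front $\alpha$ of $u$ or $v$, let superscripts $\pm$ denote one-sided values, so that $\lambda_k^\pm=\lambda_k(u^\pm,v^\pm)$. Define
$$F=\dot x_\alpha z^--f(u^-)+f(v^-),\qquad e_\alpha=|\sigma_\alpha|(|F|+\nu),\qquad \phi_k^\pm=(\lambda_k^\pm-\dot x_\alpha)\zeta_k^\pm.$$
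Then $\phi_k^-=-l_k^-\cdot F$. The RH condition gives $|\phi_k^+-\phi_k^-|\le Ce_\alpha$.

If $\alpha$ is a $k$-front, the component of $\zeta^-$ other than $\zeta_k^-$ is $O(|F|)$. Comparing $\lambda_k^+$ with the RH speed by (5), we get
$$\lambda_k^+-\dot x_\alpha=\mp(a_k+O(\varepsilon))\,\zeta_k^-+O(|F|+\nu), \tag{7}$$
with the minus sign for a front of $u$ and the plus sign for a front of $v$.

Fix $k$. The following fronts are said to *approach* a point $x$:

- fronts of the other family lying to the left of $x$ if $k=1$, or to the right if $k=2$;
- if $\zeta_k(x)\ge0$, the $k$-fronts of $u$ on the left and those of $v$ on the right;
- if $\zeta_k(x)<0$, the $k$-fronts of $u$ on the right and those of $v$ on the left.

Let $\mathcal A$ be either the set of all fronts or the set of $k$-fronts. Put
$$W(t,x)=W_0+\sum_{\alpha\in\mathcal A\text{ approaching }x}|\sigma_\alpha|\,\chi(x-x_\alpha),\qquad W^*=\sup W,$$
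where $W_0\ge\max|\sigma_\alpha|$ and $\chi\ge0$ is Lipschitz with $\chi(0)=1$. Let $s^\pm=\operatorname{sign}(\lambda_k^\pm-\dot x_\alpha)$. The front $\alpha$ contributes $P_\alpha=s^+W^+|\phi_k^+|-s^-W^-|\phi_k^-|$ to $\frac d{dt}\int W|\zeta_k|\,dx$. We claim that
$$P_\alpha\le-|\sigma_\alpha||\phi_k^-|\,\mathbf 1_{\alpha\in\mathcal A}+C(W^*+\varepsilon)e_\alpha. \tag{8}$$

If $\phi_k^+\phi_k^-\le0$, both factors are $O(e_\alpha)$ and (8) follows. Otherwise there are three cases.

1. If $s^->0>s^+$, then $P_\alpha\le-W_0|\phi_k^-|$.
2. If $s^-<0<s^+$, then by (5) $\alpha$ is a $k$-rarefaction front and $|\lambda_k^\pm-\dot x_\alpha|\le C\sigma_\alpha\le C\nu$. By (7), $|\zeta_k^-|\le C(|F|+\nu)$. So again $\phi_k^\pm=O(e_\alpha)$.
3. If $s^+=s^-=s$, then $\zeta_k^\pm$ have the same sign, and $P_\alpha=s(W^+-W^-)|\phi_k^-|+O(W^*e_\alpha)$. For a front of the other family, $s(W^+-W^-)=-|\sigma_\alpha|\mathbf 1_{\alpha\in\mathcal A}$. By (7) the same holds for a $k$-front, unless $|\zeta_k^-|\le C(|F|+\nu)$. In that exceptional case $|\sigma_\alpha||\phi_k^-|\le C\varepsilon e_\alpha$.

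This proves (8). At a collision, $W$ grows by at most $C\,\mathrm{err}$.

First let $\mathcal A$ be all fronts, $\chi=1$ and $W_0=C\delta_0$, and add the inequalities for $k=1,2$. Since $|\phi_1^-|+|\phi_2^-|\ge c|F|$ and $W^*\le C\delta_0$, the negative terms dominate. Collisions multiply the functional by at most $\exp(C\mathcal E/\delta_0)\le C$ in total. Therefore
$$\sup_{t\le1}\|z(t)\|_{L^1}+\int_0^1\sum_\alpha e_\alpha\,dt\le CN+o(1)\qquad(\nu\to0). \tag{9}$$
This gives (b).

Now let $\mathcal A$ be the $k$-fronts, $\chi(x)=e^{-|x|/\varepsilon}$ and $W_0=C\varepsilon$. For each $y$, consider
$$\sum_{\alpha\in\mathcal A}|\sigma_\alpha|\,\chi(y+\lambda_k^0t-x_\alpha).$$
It is initially $O(\varepsilon)$, by the local variation bound in $\mathcal D(\varepsilon)$. Its logarithmic derivative is $O(1)$, because $\dot x_\alpha=\lambda_k^0+O(\varepsilon)$. Its upward jumps total $O(\mathcal E)$. Hence $W^*\le C\varepsilon$. For the same reason, $|W_t+\lambda_kW_x|\le C\varepsilon$ between fronts. So (8) and (9) give
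$$\int_0^1\sum_{k\text{-fronts}}|\sigma_\alpha||\phi_k^-|\,dt\le C\varepsilon N+o(1). \tag{10}$$

The approximate measure $\mu_k$ lives on the fronts, with density $-[u_k+v_k]F_k+O(\nu|\sigma_\alpha|)$. On $k$-fronts we have $F_k=-\phi_k^-+O(\varepsilon|F|)$. On the other fronts we have $[u_k+v_k]=O(\varepsilon|\sigma_\alpha|)$. By (9) and (10), the total variation of the measure is at most $C\varepsilon N+o(1)$. Let $\nu\to0$. ∎

*Proof of Proposition 2.* Let $\gamma$ be an $i$-characteristic of $u$. Let $p,\tilde p$ be the right traces of $u,v$ on $\gamma$, so that $z=p-\tilde p$. Primes denote derivatives along $\gamma$. By Lemma 3(i),
$$Z'=(\lambda_i(p)-Df(p))z+\big(f(\tilde p)-f(p)-Df(p)(\tilde p-p)\big).$$
Put $\kappa=c_i/(\lambda_i^0-\lambda_j^0)$. By (4), the $j$-th component of $l_i(p,p)$ is $\beta(p)=2\kappa p_j+\tilde\beta(p)$, where $\tilde\beta$ vanishes to second order at $0$. Also
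$$Z_i'+\beta(p)Z_j'=a_iz_i^2+c_iz_j^2+O(\varepsilon|z|^2),\qquad Z_j'=(\lambda_i^0-\lambda_j^0)z_j+O(\varepsilon|z|).$$
Since $a_i>0$, the term $a_iz_i^2$ absorbs all errors of the form $O(\varepsilon z_i^2)$. We obtain
$$Z_i'\ge-\beta(p)Z_j'-C|Z_j'|^2, \tag{11}$$
$$Z_i'\ge-\kappa(p_j+\tilde p_j)Z_j'-\tilde\beta(p)Z_j'-C\varepsilon|Z_j'|^2. \tag{12}$$

Let $M^*=\sup_{t\le1}\|Z(t)\|_\infty$. On any subarc of $\gamma$, integration by parts gives
$$\Big|\int gZ_j'\,dt\Big|\le M^*\,(2\sup|g|+TV\,g).$$
By Lemma 3, the last factor is $O(\delta_0)$ for $g=\beta(p)$ and for $g=Z_j'$. It is $O(\varepsilon)$ for $g=\tilde\beta(p)$.

So (11) gives $Z_i\ge-M-C\delta_0M^*$ everywhere. Exchanging $u$ and $v$ gives the matching upper bound. Thus $M^*\le M+C\delta_0M^*$, which proves (a).

For a Lipschitz curve define $H(\gamma,s)=\int_s^1(p_j+\tilde p_j)Z_j'\,dt$. By (12) and (a),
$$Z_i(1,\gamma(1))\ge Z_i(s,\gamma(s))-\kappa H(\gamma,s)-C\varepsilon M \tag{13}$$
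along $i$-characteristics of $u$. Along $i$-characteristics of $v$ the reverse inequality holds, with $+C\varepsilon M$.

Write $B=(u_j+v_j)z_j$, so that $\|B(t)\|_{L^1}\le C\varepsilon N$. The divergence theorem, applied on translates $\gamma+y$ with $y\downarrow0$, gives
$$H(\gamma,s)=\int_{-\infty}^{\gamma(1)}B(1)\,dx-\int_{-\infty}^{\gamma(s)}B(s)\,dx-\mu_j\{s<t<1,\ x\le\gamma(t)\}. \tag{14}$$
Hence $|H|\le C\varepsilon N$, which proves (c).

For (d), take $x_1<y_1\le\cdots\le x_n<y_n$. Draw backward $i$-characteristics of $u$ from the points $(1,x_k)$, and of $v$ from the points $(1,y_k)$. Going backward in time, stop and remove two adjacent curves whenever they meet. The remaining curves stay ordered and still alternate between $u$ and $v$.

Add the inequalities (13), with sign $-$ for curves of $u$ and sign $+$ for curves of $v$. In both (13) and (14), the terms at meeting points cancel in pairs. Because the curves alternate, the signed sum of the indicator functions in (14) takes only the values $0$ and $1$. So the signed sum of the terms $H$ is $O(\varepsilon N)$, independently of $n$. Hence
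$$\sum_k\big(Z_i(1,y_k)-Z_i(1,x_k)\big)\le2n(1+C\varepsilon)M+C\varepsilon N.$$
The same holds for $-Z_i$. Treating positive and negative increments separately proves (d). ∎

## 4. Proof of Theorem A

Let $\mathcal S_t$ be the evolution of potentials induced by $S$. For an interval $J$, let $U^J(t)$ equal $U(t)$ on $J$ and be continued by constants outside $J$. By scaling and finite propagation speed, Proposition 2(a) with $\varepsilon=\delta_0$ gives
$$|\mathcal S_tP-\mathcal S_tQ|(x)\le2\sup_{|y-x|\le2t}|P-Q|(y) \tag{15}$$
whenever $P_x$ and $Q_x$ have compact support and variation at most $\delta_0$.

The next lemma is a local form of the uniqueness theorems in [6, 8].

**Lemma 5.** There is $\delta_1>0$ with the following property. If an entropy solution satisfies $|u|\le\delta_1$ and $TV(u(t);J)\le\delta_1$ for $t_0\le t\le t_1$, then
$$U(t_1,X)=\mathcal S_{t_1-t_0}U^J(t_0)(X)\quad\text{whenever }\operatorname{dist}(X,\mathbb R\setminus J)>2(t_1-t_0).$$

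*Proof.* Put $g(t)=\mathcal S_{t_1-t}U^J(t)(X)$. By (15),
$$|g(t+h)-g(t)|\le2\sup_{J'}|U(t+h)-\mathcal S_hU^J(t)|$$
for a fixed compact interval $J'$ in the interior of $J$. The right side is $O(h)$, so it suffices to show that it is $o(h)$ for a.e. $t$.

On our rectangle, $u$ is BV and is Lipschitz in time with values in $L^1$. For a.e. $t$, every jump point of $u(t)$ is an approximate jump point of $u$ [1, Theorem 3.108]. Fix such a $t$. Take $h_n\downarrow0$ and $x_n\to x$ in $J'$, and rescale both $u$ and the semigroup solution about $(t,x_n)$ by the factor $h_n$.

Along a subsequence, both converge in $C_tL^1_{loc}$ to entropy solutions with a common initial datum. If this datum is constant, both limits equal that constant, by the entropy inequality. Otherwise $x$ is a jump point and $(x_n-x)/h_n$ is bounded. Then both limits are the same travelling Lax shock. In either case the difference of the rescaled potentials tends to zero locally uniformly, as required. ∎

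**Lemma 6.** Let $g$ be a scalar Lipschitz function whose derivative is compactly supported and BV. For each $h>0$ there is $g^h$, with compactly supported derivative, such that
$$\|g-g^h\|_\infty\le h,\qquad TV\,g^h\le T_h(g)+h,$$
$$\|(g^h)'\|_\infty\le\|g'\|_\infty,\qquad TV((g^h)';I)\le TV(g';\bar I)\ \text{ for all open intervals }I.$$

*Proof.* We use a variant of the play operator from hysteresis theory. First let $g$ be piecewise affine. Let $x_0<\dots<x_n$ separate the maximal intervals on which $\operatorname{sign}g'$ is constant. Put $y_0=g(x_0)$, and let $y_k$ be the point of $[g(x_k)-h,g(x_k)+h]$ nearest to $y_{k-1}$. Then
$$y_k-y_{k-1}=\theta_k\big(g(x_k)-g(x_{k-1})\big)\quad\text{with }\theta_k\in[0,1].$$
Define $g^h(x_0)=y_0$, $(g^h)'=\theta_kg'$ on $(x_{k-1},x_k)$, and $(g^h)'=0$ elsewhere.

The function $g-g^h$ is monotone on each of these intervals, so it is bounded by $h$. Each jump of $(g^h)'$ is at most the corresponding jump of $g'$, because $\theta_k$ changes only where $\operatorname{sign}g'$ does.

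An upward move of $(y_k)$ ends at $g(x_k)-h$, and a downward move ends at $g(x_k)+h$. So each maximal monotone run of $(y_k)$ has length equal to the modulus of the corresponding increment of $g$, minus $2h$. For the first run one subtracts only $h$. This gives $TV\,g^h\le T_h(g)+h$.

For general $g$, apply this to piecewise affine interpolants $g_n$, with $h_n=h+\|g-g_n\|_\infty$. By (6), $T_{h_n}(g_n)\le T_h(g)$. Pass to a uniform limit. ∎

Choose parameters in the following order:

1. $\tau\in(0,1)$ so that $K\tau$ is much smaller than $\delta_0$ and $\delta_1$;
2. $r\in(0,1)$ so that $(1+4r)^2\le(1+\tau)^\delta$;
3. $\rho$ large, depending on $r$;
4. $\varepsilon_0$ small, depending on all of these.

Say that $Z(t)$ has *size at most $A$ on $I$* if $|Z(t)|\le A$ on $I$ and
$$T_h(Z_i(t);I)\le A(A/h)^\rho\qquad\text{for }0<h\le A,\ i=1,2.$$

**Lemma 7.** Let $u,v$ satisfy (3), and put $\ell=\tau t$. Let $|I|\le2\ell$, and let $J$ be $I$ enlarged by $3\ell$ on each side. Suppose $Z(t)$ has size at most $A$ on every subinterval of $J$ of length at most $\ell$. Then $Z(t+\ell)$ has size at most $(1+4r)^2A$ on $I$.

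*Proof.* Rescale time, space, $Z$ and $A$ by $\ell$, and translate the time interval to $[0,1]$. By Lemma 5 we may replace $U,V$ by the semigroup evolutions of $U^J,V^J$. Put $G=U^J-V^J$. Since $J$ is a union of eight intervals of length at most $1$,
$$T_h(G_i)+h\le N(h):=23A(A/h)^\rho\qquad(0<h\le A).$$

Apply Lemma 6 to each component of $G$, and consider the four potentials
$$V^J,\qquad V^J+G^h,\qquad V^J+G^{rh},\qquad U^J.$$
By (3), Lemma 6 and the choice of $\tau$, their derivatives lie in $\mathcal D(C\varepsilon)$. Evolve them to time $1$ and call the successive differences $P,Q,R$. Then $Z(1)=P+Q+R$.

Proposition 2(b), (d) and (a) give, respectively,
$$TV\,P\le CN(h),\qquad T_{(1+C\varepsilon)(1+r)h}(Q_i)\le C\varepsilon r^{-\rho}N(h),\qquad \|R\|_\infty\le2rh.$$
For $\varepsilon_0$ small, (6) now yields
$$T_{(1+4r)h}(Z_i(1))\le C_1A(A/h)^\rho\qquad(0<h\le A), \tag{16}$$
where $C_1$ does not depend on $r$ or $\rho$.

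Next use the three potentials $V^J$, $V^J+G^{rA}$, $U^J$. Proposition 2(c) and (a) give
$$\|Z(1)\|_\infty\le(1+C\varepsilon)(1+r)A+C\varepsilon r^{-\rho}A+2rA\le(1+4r)A.$$

Choose $\rho$ so that $(1+4r)^\rho\ge C_1$, and put $A'=(1+4r)^2A$. For $h'\le(1+4r)A$, (16) gives
$$T_{h'}(Z_i(1))\le C_1(1+4r)^{-\rho}A\,(A'/h')^\rho\le A'(A'/h')^\rho.$$
For larger $h'$ the truncated variation is zero. ∎

*Proof of Theorem A.* Fix $(t,x)$ and an integer $n\ge0$. Put
$$s=t(1+\tau)^{-n},\qquad t_k=s(1+\tau)^k,\qquad I_k=\{y:|y-x|\le4t-3t_k\},$$
and take $L=4$. On $I_0$ we have $|Z(s)|\le m+C\varepsilon s$. On an interval of length $\tau s$ we have $TV\,Z(s)\le2\varepsilon\tau s$. So $Z(s)$ has size at most $m+s$ on all such subintervals of $I_0$.

By Lemma 7 and induction, $Z(t_k)$ has size at most $(1+4r)^{2k}(m+s)$ on all subintervals of $I_k$ of length at most $\tau t_k$. Taking $k=n$ gives
$$|Z(t,x)|\le(t/s)^\delta(m+s).$$
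If $m>0$, choose $n$ so that $s$ is comparable to $\min(m,t)$. If $m=0$, let $n\to\infty$. ∎

## 5. Proof of Theorem B

Let $u$ be an entropy solution with $|u|\le\varepsilon$. For any $C^2$ entropy pair $(\hat\eta,\hat q)$, both entropies $C\|\hat\eta\|_{C^2}\,\eta\pm\hat\eta$ are convex. So $\hat\eta(u)_t+\hat q(u)_x$ is a Radon measure, dominated by $C\|\hat\eta\|_{C^2}$ times the dissipation of $\eta$. The following result therefore applies.

**Trace theorem** (Talamini [20, Theorem 1.10]). *Suppose (1) is genuinely nonlinear on a rectangle in Riemann coordinates, with $\sup\lambda_1<\inf\lambda_2$ there. Let $u$ be a weak solution with values in that rectangle, all of whose $C^2$ entropy productions are Radon measures. Then on every Lipschitz curve $h$, over a compact time interval, there are traces $u^\pm(t)$ with*
$$\operatorname*{ess\,lim}_{y\downarrow0}\int|u(t,h(t)\pm y)-u^\pm(t)|\,dt=0.$$

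Test an entropy production with
$$\varphi=g(t)\big(1-|x-h(t)|/r\big)_+ \tag{17}$$
and let $r\to0$. This shows that its restriction to the curve is $([\hat q]-h'[\hat\eta])\,dt$. In particular, the traces satisfy the RH condition and the entropy inequality.

### 5.1 Fractional regularity and characteristics

**Lemma 8.** On each compact subset of $(0,T)\times\mathbb R$,
$$\iint|u(t,x+h)-u(t,x)|^8\,dx\,dt\le C_u|h|,$$
where $C_u$ depends on $u$ and on the set.

*Proof.* We combine half-plane entropies, as in [19], with an interaction identity of the kind used in [15].

For $|k|\le C\varepsilon$, solve the Goursat problem for an entropy $\eta_k$ with $\eta_k=0$ on $\{w_i=k\}$ and $\eta_k=(w_i-k)^3$ on $\{w_j=0\}$. Along $\{w_i=k\}$, the first two $w_i$-derivatives solve homogeneous linear ODEs with zero data. So $\eta_k=(w_i-k)^3g_k(w)$, where $g_k$ is smooth and $g_k=1+O(\varepsilon)$ for $|w|\le C\varepsilon$. Normalize the flux $q_k$ to vanish on $\{w_i=k\}$. Then
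$$(\eta^\pm,q^\pm)=\pm(\eta_k,q_k)\,\mathbf 1_{\{\pm(w_i-k)>0\}}$$
are entropy pairs, bounded in $C^2$ uniformly in $k$.

Since $\partial_{w_i}q_k=\lambda_i\,\partial_{w_i}\eta_k$, the ratio $q_k/\eta_k$ is a weighted average of $\lambda_i$ over the segment from $k$ to $w_i$, with weight comparable to the square of the distance from $k$. By (4), $\partial_{w_i}\lambda_i\ge c$ and $\partial_{w_j}\lambda_i=O(\varepsilon)$. Writing $\Delta=w(p)-w(p')$, we get
$$\Xi_k(p,p'):=q^+(p)\eta^-(p')-\eta^+(p)q^-(p')\ge\eta^+(p)\eta^-(p')\,\big(c\Delta_i-C\varepsilon|\Delta_j|\big).$$
Thus $\int\Xi_k\,dk\ge c(\Delta_i)_+^8-C\varepsilon|\Delta|^8$. The sum over both families and both orders of $p,p'$ is at least $c|p-p'|^8$.

Let $\mu^\pm$ be the productions of $\eta^\pm$, and put $Y(t,x)=\int_x^{x+h}\eta^-(u(t,y))\,dy=O(h)$. Since $\Xi_k(p,p)=0$,
$$(\eta^+Y)_t+(q^+Y)_x=\Xi_k\big(u(t,x),u(t,x+h)\big)+Y\mu^++\eta^+\int_x^{x+h}\mu^-.$$
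Testing with a cutoff $\varphi$ gives $|\iint\varphi\,\Xi_k|\le C_u|h|$. To justify the products, mollify $\eta^\pm(u)$ and $q^\pm(u)$, test the resulting identity, and pass to the limit in the inequality. Replacing $h$ by $-h$ and translating $\varphi$ handles the other order. Integrate in $k$ and sum. ∎

**Lemma 9.** Let $0<\nu\le\varepsilon$. From each point with positive time there is a forward Lipschitz curve $h$ with $h'=\lambda_i^0+O(\varepsilon)$ such that, for a.e. $t$, one of the following holds:

- $(u^-,u^+)$ is an $i$-shock with RH speed $h'$;
- $u^-=u^+$ and $|h'-\lambda_i(u^\pm)|\le\nu$.

*Proof.* Lax's exponential entropies [18] provide a smooth pair with $\hat\eta>0$ and $|\hat q/\hat\eta-\lambda_i|\le\nu$. Let $\hat\mu$ be its production. Mollify $\hat\eta(u)$ and $\hat q(u)$, solve $h_n'=\hat q_n/\hat\eta_n$ from the given point, and let $h$ be a uniform limit of a subsequence.

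The mollified field has no flux across $h_n$. Passing to the limit, we get
$$\Big|\iint_{x<h(t)}\big(\hat\eta\,\varphi_t+\hat q\,\varphi_x\big)\Big|\le\int|\varphi|\,d|\hat\mu|$$
for Lipschitz test functions $\varphi$. With the choice (17), this gives
$$|\hat q(u^-)-h'\hat\eta(u^-)|\le\big|[\hat q]-h'[\hat\eta]\big|\quad\text{a.e.}$$
So $h'=\hat q/\hat\eta$ wherever $u^-=u^+$. Elsewhere, the RH condition and the entropy inequality give the first alternative. ∎

### 5.2 Relative entropy at a front

We use the method of weighted relative entropy with shifted shocks [11]; weights at rarefactions appear in [12]. The new point is that, in the normal form (4), a weight depending only on the state cancels the transversal error up to a factor $\varepsilon$.

Define
$$\eta(p|\psi)=\eta(p)-\eta(\psi)-D\eta(\psi)(p-\psi),$$
$$G_\lambda(p,\psi)=q(p)-q(\psi)-D\eta(\psi)\big(f(p)-f(\psi)\big)-\lambda\,\eta(p|\psi),$$
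$$\omega(\psi)=\exp(k_1\psi_1+k_2\psi_2),\qquad k_i=\frac{2c_i}{\lambda_j^0-\lambda_i^0}.$$
For $\lambda=\lambda_i^0+O(\varepsilon)$ and states of size $O(\varepsilon)$,
$$G_\lambda(p,\psi)=\tfrac12(\lambda_j^0-\lambda_i^0)(p_j-\psi_j)^2+O(\varepsilon|p-\psi|^2). \tag{18}$$

**Lemma 10.** Let an $i$-front $\psi^\pm=O(\varepsilon)$ of size $\sigma$ move along a curve with speed $\lambda=\lambda_i^0+O(\varepsilon)$. Let $u^\pm$ be the traces of $u$ on that curve, and put
$$z=u^+-\psi^+,\qquad D=\omega(\psi^+)G_\lambda(u^+,\psi^+)-\omega(\psi^-)G_\lambda(u^-,\psi^-).$$
Then $D\le C|\sigma|$ a.e. Suppose in addition that the front is either a rarefaction front of size at most $2\nu$ moving at its RH speed, or a shock moving along a curve from Lemma 9. Then
$$D\le|\sigma|\big(-cz_i^2+C\varepsilon z_j^2+C\nu\big)\quad\text{a.e.} \tag{19}$$

*Proof.* Write $\psi^\pm=m\pm sr/2$, where $r$ has $i$-th component $1$. Then $s$ is comparable to $\sigma$. Up to $O(s^2)$, the vector $r$ is the $i$-th eigenvector of $Df(m)$ and the RH speed is $\lambda_i(m)$.

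The derivative of $G_\lambda(p,\cdot)$ at $\psi$ in the direction $r$ is
$$-D^2\eta(\psi)\big[r,\ f(p)-f(\psi)-\lambda(p-\psi)\big].$$
Recall that $D^2\eta$ maps right eigenvectors to left eigenvectors. By (4), the third derivative of $\omega\, G_\lambda(p,\cdot)$ in the direction $r$ is $2a_i+O(\varepsilon)$. Expanding about $m$, with $\xi=p-m$, we obtain
$$\big[\omega\,G_\lambda(p,\cdot)\big]_{\psi^-}^{\psi^+}=s\Big\{(\lambda-\lambda_i(m))\xi_i-a_i\xi_i^2+\frac{a_is^2}{12}+O(\varepsilon)\big(|\xi|^2+s^2+|\lambda-\lambda_i(m)|^2\big)\Big\}. \tag{20}$$
Here the term $-c_i\xi_j^2$ has cancelled against the derivative of $\omega$, by (18) and the choice of $k_i$.

For every $\psi$ we have $G_\lambda(u^+,\psi)-G_\lambda(u^-,\psi)=[q]-\lambda[\eta]\le0$. So $D$ is at most the left side of (20) with $p=u^+$. This proves $D\le C|\sigma|$, and it proves (19) for rarefaction fronts.

Now let $s<0$. At a cost $O(\nu|\sigma|)$, we may assume $\lambda=\lambda_i(u^-,u^+)$ in both alternatives of Lemma 9. Let $m+y$ be the midpoint of $u^\pm$, and put $s'=u_i^+-u_i^-\le0$. Then
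$$\lambda-\lambda_i(m)=2a_iy_i+O(\varepsilon)(|y|+|s'|),\qquad [q]-\lambda[\eta]=\big(a_i/6+O(\varepsilon)\big)s'^3.$$
The second formula is the classical cubic expansion of the dissipation at a weak shock. Using (20) with $p=u^-$, we find
$$D=a_i\Big(sy_i^2+\frac{(s'-s)^2(2s'+s)}{12}\Big)+\mathcal R,\qquad |\mathcal R|\le C\varepsilon\big(|s||X|^2+|s'|^3\big), \tag{21}$$
where $X=(s,s',y)$.

This bound must be improved near the line $y=0$, $s'=s$. The remainder $\mathcal R$ is a smooth function of $(m,X)$. Estimate (21) holds for either sign of $s$ and $s'$, with $\varepsilon$ replaced by $|m|+|X|$. So the $X$-derivatives of $\mathcal R$ of order at most two vanish at $X=0$, and those of order three vanish at $(m,X)=0$. Hence $D_X^2\mathcal R=O(\varepsilon|X|)$.

On the line $y=0$, $s'=s$ we have $u^\pm=\psi^\pm$. So both $D$ and the polynomial in (21) vanish there, together with their gradients. For $|X|\le4|s|$, Taylor's formula therefore gives
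$$|\mathcal R|\le C\varepsilon\big(|s||y|^2+(|s|+|s'|)(s'-s)^2\big).$$
For $|X|>4|s|$ the same bound follows directly from (21). Since $s<0$ and $s'\le0$, we conclude that
$$D\le|s|\big(-cy_i^2-c(s'-s)^2+C\varepsilon y_j^2\big).$$
Finally, $z_i=y_i+(s'-s)/2$ and $z_j=y_j+O(\varepsilon)(|y|+|s'-s|)$. This gives (19). ∎

### 5.3 One regularizing step

Call a time *good* if it is a Lebesgue point of $t\mapsto u(t)\in L^1_{loc}$. The idea of transferring a one-sided estimate from shifted comparison functions comes from the scalar work of Krupa and Vasseur [17].

**Proposition 11.** There is a constant $C_*$, depending only on $f$, such that the following holds for every $\Theta\ge1$ and all $\varepsilon\le\varepsilon(\Theta)$.

Let $u$ be an entropy solution near $[0,T]\times\mathbb R$ with $|u|\le\varepsilon$, where $\frac12\le T\le1$ and the times $0,T$ are good. Let $v^0$ satisfy $|v^0|\le\varepsilon$ and $TV\,v^0\le\Theta$ on $[-2,3]$. Then there is $v^1$ on $[0,1]$, with $|v^1|\le\varepsilon$, such that
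$$TV(v^1;I)\le C_*|I|+C_\Theta\,\varepsilon\quad\text{for all intervals }I\subset[0,1],$$
$$\|u(T)-v^1\|_{L^2(0,1)}\le C_*\|u(0)-v^0\|_{L^2(-2,3)}.$$

*Proof.* **The comparison pattern.** Extend $v^0$ by zero, approximate it by step functions, and build a front pattern $\psi$ whose shocks follow curves from Lemma 9.

To keep collisions binary, intervene shortly before the $n$-th collision would occur. Give the shocks generic constant speeds $\lambda_i^0+O(\varepsilon)$ that force a binary collision within time $2^{-n}\nu$. This is possible because any colliding adjacent pair from one family contains a shock. After the collision, restart the curves of Lemma 9. By Lemma 1 the construction reaches time $T$. The interventions last at most $\nu$ in total.

**The $L^2$ estimate.** Let $\Sigma_k(t,x)$ be the total strength of the $k$-fronts to the left of $x$. Put $b=\exp(C_2\varepsilon(\Sigma_2-\Sigma_1))$ and
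$$E(t)=\int\varphi\,b\,\omega(\psi)\,\eta(u|\psi)\,dx.$$
Here $0\le\varphi\le1$ satisfies $\varphi_t+\frac32|\varphi_x|\le0$, $\varphi(0)$ is supported in $[-2,3]$, and $\varphi(T)=1$ on $[0,1]$.

Between collisions, the entropy inequality bounds $E'$, in distributions, by the sum over fronts of
$$\varphi\,\big\{b^-D+(b^+-b^-)\,\omega(\psi^+)\,G_\lambda(u^+,\psi^+)\big\}.$$
By (18), the second term in braces is at most $b^-C_2\varepsilon|\sigma|(-cz_j^2+C\varepsilon z_i^2)$. Choose $C_2$ large, depending only on $f$. By (19), the whole expression is then at most $C\nu|\sigma|$. During interventions it is at most $C|\sigma|$.

Collisions change $\log b$ by at most $C\varepsilon\Theta$ in total. Also, $u$ is weakly continuous in time, and the one-sided weak limits of $\eta(u)$ can only jump down. Hence, for $\varepsilon\Theta$ small, $\frac12\le b\omega\le2$ and
$$E(T)\le2E(0)+C_\Theta\nu. \tag{22}$$

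**Decay of the pattern.** Call a rarefaction front at time $T$ *old* if it has existed since time $0$. The other rarefaction fronts have total size at most $C\mathcal E$.

Fix $x<y$. Let $X(t)<Y(t)$ be the paths of the first and last old $i$-fronts lying in $(x,y)$ at time $T$, if there are at least two. Let $d(t)$ be the sum of the sizes of the $i$-fronts strictly between them. Let $\Sigma(t)$ be the total strength of all fronts between them.

A surviving rarefaction front absorbs shocks of total strength $O(\nu)$. So $d(t)=d(T)+O(\nu+\mathcal E')$, where $\mathcal E'$ is the sum of the interaction errors in this strip. By (5),
$$Y'-X'=2a_i\,d(t)+O\big(\nu+\varepsilon\Sigma(t)\big).$$
Integrating over $[0,T]$ gives
$$d(T)\le C\Big(y-x+\nu+\mathcal E'+\varepsilon\int_0^T\Sigma\,dt\Big).$$
If there are fewer than two old $i$-fronts in $(x,y)$, set $d=0$.

The increment of $w_i(\psi(T))$ from $x$ to $y$ is at most $d(T)+C\nu$, plus the sizes of the new rarefaction fronts in $(x,y)$, plus $C\varepsilon^2$ times the strength of the $j$-fronts there. Disjoint intervals have disjoint strips. So for $n$ disjoint intervals $(x_k,y_k)\subset I$,
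$$\sum_{k=1}^n\big(w_i(\psi(T,y_k))-w_i(\psi(T,x_k))\big)\le C|I|+C_\Theta\varepsilon+Cn\nu. \tag{23}$$

**The limit.** Let $\nu\to0$, and let $\bar w$ be a weak-$*$ limit of $w(\psi(T))$. Averaging (23) over the endpoints shows that the positive variation of $\bar w_i$ on $I$ is at most $C|I|+C_\Theta\varepsilon$. Since $|\bar w|\le C\varepsilon$, its total variation obeys a bound of the same form.

By (22) and weak lower semicontinuity,
$$\|w(u(T))-\bar w\|_{L^2(0,1)}\le C\|u(0)-v^0\|_{L^2(-2,3)}.$$
Let $v^1$ be the state with Riemann coordinates $\bar w$, truncated componentwise to $[-\varepsilon,\varepsilon]$. ∎

### 5.4 Iteration

Fix an integer $\Lambda>\max(2,(3C_*)^9)$. Put $K_0=C_*+1$ and $\Theta=6\Lambda K_0$. Take $\varepsilon$ small in terms of $\Theta$.

Fix a large bounded spatial interval. Let $d(s,\ell)$ be the $L^2$ distance on it between $u(s)$ and its averages over dyadic intervals of length $\ell$. Lemma 8 gives $\int d(s,\ell)^2ds\le C_u\ell^{1/4}$, locally in time. Multiply by $\ell^{-2/9}$ and sum over dyadic $\ell\le1$. For a.e. $s$ we obtain
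$$d(s,\ell)\le C_s\,\ell^{1/9}. \tag{24}$$

For $t>s$, put $\ell_n=(t-s)\Lambda^{-n}$ and $t_n=s+\ell_n$. For almost every pair $(s,t)$, (24) holds and the times $s,t_0,t_1,\dots$ are all good. Let $I_0$ be an interval of length $\ell_0$, and let $I_{n+1}$ be $I_n$ enlarged by $3\ell_n$ on each side. These intervals stay bounded.

Let $e_n$ be the $L^2(I_n)$ distance from $u(t_n)$ to the set of functions that are bounded by $\varepsilon$ and have variation at most $K_0$ on every interval of length $\ell_n$.

Cover $I_n$ by consecutive intervals of length $\ell_n$. Apply Proposition 11, rescaled, on each of them, from time $t_{n+1}$ to time $t_n$, and glue the results. On any interval of length $\ell_n$, the glued function has variation at most $C_*+C_\Theta'\varepsilon\le K_0$. The base intervals overlap at most five times. Hence
$$e_n\le3C_*\,e_{n+1}.$$
Starting instead from time $s$, with the step functions in (24), gives $e_n\le C_s'\ell_n^{1/9}$ for large $n$. Therefore
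$$e_1\le C_s'(3C_*)^{n-1}\ell_n^{1/9}\longrightarrow0.$$

One more application of Proposition 11 now gives
$$TV(u(t);I)\le C_*\frac{|I|}{t-s}+C_\Theta\varepsilon\qquad\text{for }I\subset I_0.$$
The constant $\Theta$ depends only on $f$. Covering longer intervals and letting $s\downarrow0$ proves Theorem B for a.e. $t$. Weak continuity in time and lower semicontinuity of the variation extend it to every $t$. ∎

## 6. Proof of Corollary C

Existence follows from (2). By Theorem B, every sufficiently small entropy solution satisfies (3), with a fixed $K$ and with $\varepsilon$ replaced by $C\varepsilon$. Theorem A then gives uniqueness. Time translates of these solutions are again small entropy solutions. So the evolution is a semigroup on the invariant set of all states $u(t)$.

Let $I$ be an interval of length $t$. Integration by parts and (3) give
$$\int_I|u(t)-v(t)|^2dx\le C\sup_I|Z(t)|. \tag{25}$$
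Let $I^*$ be $I$ enlarged by $Lt$ on each side, and normalize $Z(0)$ to vanish at a point of $I$. Then $m\le\int_{I^*}|\bar u-\bar v|\le Ct$, so Theorem A yields
$$\int_I|u(t)-v(t)|^2dx\le Ct^\delta\Big(\int_{I^*}|\bar u-\bar v|\,dx\Big)^{1-\delta}.$$
Cover $[-R,R]$ by $O(R/t)$ such intervals and apply Hölder's inequality. This proves the stated estimate.

Finally, weak-$*$ convergence of bounded data implies locally uniform convergence of their normalized primitives. Theorem A and (25) then give $L^2_{loc}$ convergence at each positive time. ∎
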